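\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\PGL{\operatorname{PGL}}
\def\PSL{\operatorname{PSL}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\Ad{\operatorname{Ad}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\norm{\operatorname{N}}
\def\reg{\mathrm{reg}}
\def\eps{\varepsilon}
\def\FF{\mathbb{F}}
\def\EE{\mathbb{E}}
\def\Ade{\mathbb{A}}
\def\Fp{\mathbf{F}_p}
\def\fo{\mathfrak{o}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fd{\mathfrak{d}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\En{\mathcal{E}}
\def\cG{\mathcal{G}}
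\def\cR{\mathcal{R}}

\begin{document}

\title[Mass equidistribution of newforms]{Mass equidistribution of newforms on
unitary Shimura varieties and division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the projective multiplicative group, or a projective unitary group,
of a division algebra of prime degree over a number field. We prove that the
mass of a newform on $G$ without self-twist equidistributes as its level tends
to infinity in a set of density one, uniformly in the weight and the spectral
parameter. It is enough that the level avoid one fixed split prime and be
exactly divisible by a growing number of split primes of degree one. The
theorem is unconditional, and applies to holomorphic newforms on compact Shimura
varieties of arbitrarily large dimension.

In degree greater than two there is no triple product formula, and the proof
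uses no $L$-functions. It combines Atkin--Lehner symmetry, expansion in
$\SL_n(\mathbb{Z}/q\mathbb{Z})$, and a positive commutator identity for a single
Hecke operator.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of main result}\label{sec:statement}
Let $\FF$ be a number field with adele ring $\Ade$, and let $n$ be a prime
number. Throughout, $G$ is an $\FF$-group that becomes isomorphic, over an
extension $\EE/\FF$ of degree at most two, to $\PGL_1(D)$ for a central division
$\EE$-algebra $D$ of degree $n$. The examples to keep in mind are $\PGL_1(D)$
itself, with $\EE=\FF$, and the projective unitary group of an involution of the
second kind on $D$. The quotient $X=G(\FF)\backslash G(\Ade)$ is compact. Let
$\mu$ be its invariant probability measure.

Fix an integral model of $G$. Call a prime $\fp$ of $\FF$ \emph{split} if it
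splits completely in $\EE$ and the model is isomorphic to $\PGL_n$ over
$\fo_\fp$; the second condition excludes only finitely many primes. For split
$\fp$ with uniformizer $\varpi_\fp$, put
\[
K_\fp=\PGL_n(\fo_\fp),\qquad a_\fp=\diag(\varpi_\fp,1,\dotsc,1),\qquad
K_0(\fp)=K_\fp\cap a_\fp K_\fp a_\fp^{-1}.
\]

By an \emph{eigenform} we mean a nonzero vector $f$ in an irreducible
subrepresentation $\pi$ of $L^2(X)$. It has \emph{no self-twist} if
$\pi\otimes\chi\not\cong\pi$ for each nontrivial character $\chi$ of $G(\Ade)$
that is trivial on $G(\FF)$. It is \emph{new at} a split prime $\fp$ if
$\pi_\fp$ is generic of conductor $\fp$ and $f$ is fixed by $K_0(\fp)$. Let
$\omega(f)$ be the number of split primes of degree one (that is, of prime norm)
at which $f$ is new.

\begin{theorem}\label{thm:main}
Fix a split prime $\fl$ and a function $\phi\in C(X)$. Let $f$ run through a
sequence of $K_\fl$-invariant eigenforms with no self-twist. Then
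\begin{equation}\label{eq:que}
\frac{\int\phi|f|^2\,d\mu}{\int|f|^2\,d\mu}\longrightarrow\int\phi\,d\mu
\end{equation}
as $\omega(f)\to\infty$.
\end{theorem}

Nothing is assumed about $f$ at the other places. In particular its archimedean
type may stay fixed or vary in any way. The condition on self-twists plays the
role of the nondihedral hypothesis in \cite{NelsonHilbert}: it makes the
connected components of the associated locally symmetric spaces receive their
correct shares of the mass.

Call an eigenform a \emph{newform of level} $\fn$ if it is $K_\fp$-invariant at
each split $\fp\nmid\fn$ and new at each split $\fp$ that exactly divides $\fn$.
Since a typical ideal has many prime factors, we obtain the following.

\begin{corollary}\label{cor:density}
There is a set $\mathcal{N}$ of integral ideals of $\FF$, of natural density one
and depending only on $G$, such that \eqref{eq:que} holds for every
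$\phi\in C(X)$ and every sequence of newforms with no self-twist whose levels
tend to infinity in $\mathcal{N}$.
\end{corollary}

Suppose that $\FF$ is totally real, $\EE$ is a CM field and $G$ is unitary. The
quotient of $X$ by a maximal compact subgroup at infinity and a fixed level
subgroup is then a compact Shimura variety $Y$. For instance, if $G$ has
signature $(n-1,1)$ at one real place and is definite at the others, then $Y$ is
uniformized by the complex ball of dimension $n-1$. Corollary \ref{cor:density}
says that for $\fn\in\mathcal{N}$ of large norm, the Petersson measure of
\emph{every} holomorphic newform of level $\fn$ without self-twist, of any
weight, pushes forward to a nearly uniform measure on $Y$.

Holowinsky and Soundararajan \cite{HS} proved mass equidistribution for
holomorphic eigenforms of large weight on the modular curve, and Nelson
\cite{NelsonHilbert} extended their theorem to Hilbert modular varieties. The
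level aspect was conjectured for $\GL_2/\mathbb{Q}$ by Kowalski, Michel and
VanderKam \cite{KMV}, and proved by Nelson \cite{NelsonLevel} and by Nelson,
Pitale and Saha \cite{NPS}; see \cite{GP} for a recent refinement. The prime
power aspect for $\GL_2$ has also been treated by ergodic methods
\cite{NelsonPadic}.

Much less is known beyond $\GL_2$. Silberman and Venkatesh \cite{SV} extended
Lindenstrauss's theorem \cite{Lin} to division algebras of prime degree. Their
result concerns Maass forms of fixed level and large eigenvalue, and depends on
an invariance under a flow that holomorphic forms do not have. For Siegel
modular forms, equidistribution is known on average over a basis \cite{CL}, and
for Saito--Kurokawa lifts under the generalized Riemann hypothesis \cite{JLS}.
Averaged results for locally symmetric spaces of growing volume appear in
\cite{BMMP}. For $n\geq3$ we know of no published result over a number field
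that treats individual newforms of growing squarefree level, even conditionally
on the Riemann hypothesis.

\begin{remark}\label{rmk:limits}
We do not prove equidistribution along prime levels, or in the weight aspect at
a fixed level. For a fixed level with many prime factors, Theorem \ref{thm:main}
gives an error that is small uniformly in the weight, but need not tend to zero
with it. We obtain no useful rate. The hypothesis that $n$ be prime enters only
through Lemma \ref{lem:subgroups}.
\end{remark}

\subsection{Motivation}
The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} and its
holomorphic analogues make sense on every arithmetic quotient. The proofs in
\cite{HS,NelsonHilbert,NelsonLevel,NPS}, however, use two features of $\GL_2$:
the Fourier coefficients of an eigenform are Hecke eigenvalues, and the integrals
$\int\phi|f|^2$ are given by central $L$-values. A compact quotient has no cusp
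at which to expand. Moreover, for $n\geq3$ the invariant trilinear forms on
representations of $\GL_n$ are far from unique, so no such $L$-value formula is
expected. One would like to know whether mass equidistribution for individual
forms survives the loss of these features. Theorem \ref{thm:main} shows that it
does, for almost all levels.

\subsection{Overview of proof}
Normalize $\|f\|_2=1$ and suppose that $\phi$ is orthogonal to the characters.
If $f$ is new at $\fp$, then a form of Atkin--Lehner symmetry gives
\begin{equation}\label{eq:AL}
\int\phi(x)|f(x)|^2\,d\mu(x)=\int\phi(xa_\fp)|f(x)|^2\,d\mu(x).
\end{equation}
The translates $\phi(\cdot\,a_\fp)$ are nearly orthogonal. If $\|f\|_4$ were
bounded, Bessel's inequality would show that the right side of \eqref{eq:AL} is
small for all but boundedly many $\fp$, and we would be done. No such bound is
available. We prove the same conclusion without it, for any eigenfunction of one
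Hecke operator $T$ at $\fl$ (Theorem \ref{thm:shifted}). There are three steps.

\begin{enumerate}
\item A point of $X$ has, for each large split $\fp$, a coordinate in the finite
projective space $K_\fp/K_0(\fp)$. An $S$-arithmetic group $\Gamma$ acts on these
spaces. We divide the primes into blocks of rapidly increasing size, and
consider the law under $|f|^2d\mu$ of the coordinates in one block, given those
in the earlier blocks. For some block, this conditional law is almost
equivariant along the Hecke correspondence. Where it is close to uniform, the
contribution to \eqref{eq:AL} is small.
\item Where it is far from uniform, it provides an almost equivariant field of
unit vectors in a congruence representation of $\Gamma$ of large conductor. By
the method of Bourgain and Gamburd \cite{BG}, in the form due to Varj\'u
\cite{Varju}, we convert this into an almost equivariant field in
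$\ell^2(\Gamma)$. The corresponding part of $f$ then lifts to a square-integrable
approximate eigenfunction of $T$ on $G(\Ade)$ itself.
\item On the building of $G(\FF_\fl)$, a positive commutator identity forces a
square-integrable approximate eigenfunction to be nearly constant on large
pieces of horospheres. Such pieces equidistribute in $X$.
\end{enumerate}

The choice of a block in the first step is an $L^2$ version of Tao's entropy
decrement argument \cite{Tao}. The second step uses an exhaustion by F{\o}lner
sets of the kind found in \cite{CFW}. The commutator argument in the third goes
back to Putnam \cite{Putnam}. That a single Hecke operator can be enough for
quantum unique ergodicity was discovered, for Maass forms, by Brooks and
Lindenstrauss \cite{BL}.

\subsection{Plan for the paper}
Notation is fixed in \S\ref{sec:prelim}. In \S\ref{sec:reduction} we prove
\eqref{eq:AL} and deduce the results above from Theorem \ref{thm:shifted}. That
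theorem is proved in \S\ref{sec:key} from two independent propositions, whose
proofs occupy \S\ref{sec:building} and \S\ref{sec:transfer}. The appendices
supply the group theory needed in \S\ref{sec:transfer}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Asymptotic notation}
The field $\FF$, the group $G$, the prime $\fl$ and the test function $\phi$ of
\S\ref{sec:test} are fixed. All constants may depend on them.

\subsection{Measures and masses}
We normalize Haar measure on $G(\Ade)$ so that it induces $\mu$ on $X$. For a
unit vector $f\in L^2(X)$ we write $\mu_f$ for the probability measure
$|f|^2d\mu$, and $\mu_f(\phi)=\int\phi\,d\mu_f$.

\subsection{The Hecke operator}\label{sec:hecke}
Put $\ell=\norm\fl$ and $\varpi=\varpi_\fl$. We identify
$\mathcal{V}=G(\FF_\fl)/K_\fl$ with the set of homothety classes of lattices
$L\subset\FF_\fl^n$, the base point being $L_0=\fo_\fl^n$. For functions on
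$\mathcal{V}$ define
\[
T\Phi(L)=\ell^{-(n-1)/2}\sum_{L'\subset L,\ [L:L']=\ell}\Phi(L').
\]
This is the normalized Hecke operator of the double coset $K_\fl a_\fl K_\fl$, so
it also acts on right $K_\fl$-invariant functions on $X$ and on $G(\Ade)$. It is
bounded on the corresponding $L^2$ spaces, and it is normal because the spherical
Hecke algebra is commutative.

Let $e$ be the line spanned by the first basis vector $e_1$, and define
\[
\sigma:\mathcal{V}\to\mathcal{V},\qquad\sigma L=L+\varpi^{-1}(L\cap e).
\]
This map commutes with the stabilizer of $e$ in $G(\FF_\fl)$, which is transitive
on $\mathcal{V}$. The fiber of $\sigma^R$ over $L_0$ consists of the lattices
$L\subset L_0$ for which $L_0/L$ is isomorphic to $\fo_\fl/\varpi^R$ and is
generated by $e_1$. It is stable under the matrices congruent to $1$ modulo
$\varpi$. It is also the orbit $N_0a_\fl^RL_0$, where $N_0\cong\fo_\fl^{n-1}$ is
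the group of integral unipotent matrices that differ from the identity only in
the first row.

\subsection{Characters and test functions}\label{sec:test}
An \emph{automorphic character} is a unitary character of $G(\Ade)$ that is
trivial on $G(\FF)$. Only finitely many are trivial on a given open subgroup of
$G(\Ade_f)$. A \emph{test function} is a function $\phi\in C(X)$ with
$|\phi|\leq1$ that is orthogonal to every automorphic character and is invariant
under $K_\fl$ and under some open subgroup of $G(\Ade_f)$.

\begin{lemma}\label{lem:mixing}
Let $\phi$ be a test function. With probability Haar measures on $K_\fp$ and
$N_0$, we have, uniformly in $x\in X$,
\begin{align}
\int_{K_\fp}\phi(xka_\fp)\,dk&\to0\quad\text{as }\norm\fp\to\infty
\text{ through split primes},\label{eq:mix1}\\
\int_{N_0}\phi(xua_\fl^R)\,du&\to0\quad\text{as }R\to\infty.\label{eq:mix2}
\end{align}
\end{lemma}

\begin{proof}
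The adelic mixing theorem of Gorodnik, Maucourant and Oh \cite{GMO} asserts that
if $\phi\in L^2(X)$ is orthogonal to the automorphic characters, then
$\langle g\phi,\phi\rangle\to0$ as $g\to\infty$ in $G(\Ade)$. The squared $L^2$
norms of our two functions of $x$ are
\[
\int_{K_\fp}\langle a_\fp^{-1}ka_\fp\phi,\phi\rangle\,dk
\quad\text{and}\quad
\int_{N_0}\langle a_\fl^{-R}ua_\fl^R\phi,\phi\rangle\,du.
\]
In the first, $a_\fp^{-1}ka_\fp\notin K_\fp$ unless $k\in K_0(\fp)$, and the
measure of $K_0(\fp)$ tends to zero. In the second,
$a_\fl^{-R}ua_\fl^R\to\infty$ for each $u\neq1$. So both norms tend to zero. The
functions are invariant under one fixed open subgroup of $G(\Ade_f)$ (for the
second family, see \S\ref{sec:hecke}), and they inherit the modulus of continuity
of $\phi$ under $G(\FF_\infty)$. They are therefore equicontinuous on the compact
space $X$, and the convergence is uniform.
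\end{proof}

\subsection{A fundamental domain}\label{sec:domain}
Fix a test function $\phi$. Choose a finite set $S$ of places, containing $\fl$
and the infinite places, and put $K^S=\prod_{\fp\notin S}G(\fo_\fp)$. We take $S$
so large that $G$ is a semisimple group scheme with free Lie algebra over the
ring $\fo_S$ of $S$-integers, that $\phi$ is $K^S$-invariant, and that
$G(\Ade)=G(\FF)G(\FF_S)K^S$. Then
\[
X=\Gamma\backslash\bigl(G(\FF_S)\times K^S\bigr),\qquad\Gamma=G(\fo_S).
\]
The group $\Gamma$ acts freely, properly and cocompactly on $G(\FF_S)/K_\fl$. So
it has a relatively compact, right $K_\fl$-invariant Borel fundamental domain
$\Omega_S$ in $G(\FF_S)$. We identify $X$ with $\Omega=\Omega_S\times K^S$.

Fix a compact, symmetric, bi-$K_\fl$-invariant set $C\subset G(\FF_\fl)$ that
supports the Hecke operators $1$, $T$, $T^*$ and $T^*T$. Let $dg$ be Haar measure
scaled to give $C$ volume one. For $x\in\Omega$ and $g\in C$ write
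\begin{equation}\label{eq:cocycle}
xg=sx',\qquad s=s(x,g)\in\Gamma,\quad x'\in\Omega.
\end{equation}
The elements $s(x,g)$ form a finite symmetric set $\Sigma\ni1$. The map
$(x,g)\mapsto(x',g^{-1})$ is a measure-preserving involution of $\Omega\times C$,
and it replaces $s$ by $s^{-1}$.

\subsection{Congruence representations}\label{sec:congruence}
For split $\fp\notin S$, the set $Y_\fp=K_\fp/K_0(\fp)$ is the set of hyperplanes
in $(\fo/\fp)^n$. The group $\SL_n(\fo/\fp)$ acts doubly transitively on it, so
$\ell^2(Y_\fp)=\mathbf{1}\oplus\rho_\fp$ with $\rho_\fp$ irreducible.

A \emph{modulus} is a product $\fq$ of split primes of degree one, outside $S$,
whose norms are distinct. It is \emph{$p_0$-rough} if all these norms exceed
$p_0$. Put $Y_\fq=\prod_{\fp|\fq}Y_\fp$ and
$\rho_\fq=\bigotimes_{\fp|\fq}\rho_\fp$, so that
\begin{equation}\label{eq:decomp}
\ell^2(Y_\fq)=\bigoplus_{\fd|\fq}\rho_\fd.
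\end{equation}
The group $\Gamma$ acts on these objects by reduction modulo $\fq$. With
$q=\norm\fq$ we have $|Y_\fq|\leq q^n$, and $\rho_\fq$ is an irreducible
representation of $\SL_n(\mathbb{Z}/q\mathbb{Z})$ of dimension at least $q$.

A point $x=(x_S,k)\in\Omega$ has the coordinate
$y_\fq(x)=(k_\fp K_0(\fp))_{\fp|\fq}\in Y_\fq$. In the notation
\eqref{eq:cocycle},
\begin{equation}\label{eq:equivariance}
y_\fq(x')=s^{-1}y_\fq(x).
\end{equation}

\section{Reduction to a bound for shifted masses}\label{sec:reduction}

Our main results rest on the following substitute for Bessel's inequality. It
assumes nothing about $f$ away from $\fl$.

\begin{theorem}\label{thm:shifted}
For each test function $\phi$ and each $\eps>0$ there is a number $W$ with the
following property. If $f\in L^2(X)$ is a $K_\fl$-invariant unit vector and an
eigenfunction of $T$, then
\[
\Bigl|\int\phi(xa_\fp)\,d\mu_f(x)\Bigr|\leq\eps
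\]
for all but at most $W$ of the split primes $\fp$ of degree one.
\end{theorem}

We prove it in \S\ref{sec:key}. To apply it we need \eqref{eq:AL}.

\begin{lemma}\label{lem:AL}
If the eigenform $f$ is new at $\fp$ and $\phi\in C(X)$ is $K_\fp$-invariant,
then \eqref{eq:AL} holds.
\end{lemma}

\begin{proof}
By newvector theory \cite{JPSS}, the representation $\pi_\fp$ has no
$K_\fp$-fixed vector, and its $K_0(\fp)$-fixed vectors form a line $\mathbb{C}v$.
Thus $f=v\otimes w$ with $w$ a vector at the places other than $\fp$. By
Frobenius reciprocity, $\rho_\fp$ occurs exactly once in $\pi_\fp|_{K_\fp}$, say
on the subspace $V$, and $v\in V$.

The vector $v'=\pi_\fp(a_\fp)^{-1}v$ is fixed by
$K_\fp\cap a_\fp^{-1}K_\fp a_\fp$, which is the stabilizer of a line in
$(\fo/\fp)^n$. A linear map fixes as many lines as hyperplanes, so the
permutation representation of $K_\fp$ on lines is again
$\mathbf{1}\oplus\rho_\fp$. Hence $v'\in V$.

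The sesquilinear form $(f_1,f_2)\mapsto\int\phi f_1\overline{f_2}\,d\mu$ on
$V\otimes w$ is $K_\fp$-invariant. By Schur's lemma it is a multiple of the inner
product. So $\int\phi|f|^2$ does not change when $f$ is replaced by
$v'\otimes w=f(\cdot\,a_\fp^{-1})$, and a change of variables gives
\eqref{eq:AL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Normalize $\|f\|_2=1$. By uniform approximation we may assume that $\phi$ is
invariant under an open subgroup of $G(\Ade_f)$. Averaging $\phi$ over $K_\fl$
changes neither side of \eqref{eq:que}. Then $\phi$ is a finite linear
combination of automorphic characters and a test function. If $\chi\neq1$ is an
automorphic character, then $\mu_f(\chi)=\langle\chi f,f\rangle=0$, because $f$
has no self-twist.

It remains to treat a test function $\phi$. The $K_\fl$-fixed vectors of
$\pi_\fl$ form a line, so $f$ is an eigenfunction of $T$. Given $\eps>0$, as soon
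as $\omega(f)>W+|S|$ there is a prime $\fp\notin S$ to which both Theorem
\ref{thm:shifted} and Lemma \ref{lem:AL} apply. Then $|\mu_f(\phi)|\leq\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
For $\phi\in C(X)$ and $\eps>0$, let $\mathcal{B}(\phi,\eps)$ be the set of $\fn$
for which some unit newform of level $\fn$ with no self-twist has
$|\mu_f(\phi)-\mu(\phi)|>\eps$. Fix $r$ distinct split primes. Applying Theorem
\ref{thm:main} with each of them as $\fl$, we find that every
$\fn\in\mathcal{B}(\phi,\eps)$ either is divisible by all $r$ of them or is
exactly divisible by only a bounded number of split primes of degree one. Ideals
of the first kind have density at most $2^{-r}$. Those of the second kind have
density zero, since $\sum1/\norm\fp$ diverges over such primes. As $r$ is
arbitrary, $\mathcal{B}(\phi,\eps)$ has density zero.

Let $\phi$ range over a countable dense subset of $C(X)$ and $\eps$ over the
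positive rationals. A diagonal argument produces a set $\mathcal{N}$ of density
one that meets each of the sets $\mathcal{B}(\phi,\eps)$ in a finite set.
\end{proof}

\section{The key arguments}\label{sec:key}

In this section we state two propositions and deduce Theorem \ref{thm:shifted}
from them. The first is an equidistribution statement on $G(\Ade)$, to which we
pull back the test function $\phi$.

\begin{proposition}\label{prop:building}
For each $\eps>0$ there is a $\delta>0$ with the following property. If
$\Phi\in L^2(G(\Ade))$ is right $K_\fl$-invariant, $\|\Phi\|\leq1$, and
$\|(T-\lambda)\Phi\|\leq\delta$ for some $\lambda\in\mathbb{C}$, then
\[
\Bigl|\int_{G(\Ade)}\phi|\Phi|^2\Bigr|\leq\eps.
\]
\end{proposition}

\begin{proof}
See \S\ref{sec:building}.
\end{proof}

\begin{definition}\label{def:network}
A \emph{network} is a finite $\Gamma$-set $B$ together with nonnegative numbers
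$m(b)$ and $c(b,s)$, for $b\in B$ and $s\in\Sigma$, such that
\[
\sum_bm(b)\leq1,\qquad\sum_sc(b,s)\leq m(b),\qquad c(b,s)=c(s^{-1}b,s^{-1}).
\]
We regard $(b,s)$ as an edge from $b$ to $s^{-1}b$ of conductance $c(b,s)$. If
$\rho$ is a unitary representation of $\Gamma$, the \emph{energy} of a map
$b\mapsto u_b$ from $B$ to the space of $\rho$ is
\[
\En(u)=\sum_{b,s}c(b,s)\,\|u_b-\rho(s)u_{s^{-1}b}\|^2.
\]
We let $\Gamma$ act on $\ell^2(\Gamma)$ by
$(\reg(s)\xi)(\gamma)=\xi(\gamma s)$.
\end{definition}

\begin{proposition}\label{prop:transfer}
For each $\eta>0$ there are $\delta>0$, $A\geq1$ and $p_0$ with the following
property. Let $B$ be a network and $B_1\subset B$. Let $\rho$ be a finite direct
sum of representations $\rho_\fd$, where each $\fd\neq(1)$ is a $p_0$-rough
modulus with $\norm\fd\geq|B|^A$. Suppose that there is a map $u$ from $B$ to the
space of $\rho$ with
\[
\|u_b\|=1_{B_1}(b),\qquad\En(u)\leq\delta.
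\]
Then there is a map $\xi:B\to\ell^2(\Gamma)$ with
\[
\xi_b\geq0,\qquad\|\xi_b\|=1_{B_1}(b),\qquad\En(\xi)\leq\eta.
\]
\end{proposition}

\begin{proof}
See \S\ref{sec:transfer}.
\end{proof}

From now on $f$ is as in Theorem \ref{thm:shifted}, with $Tf=\lambda f$. It gives
rise to networks as follows. Let $B=Y_{\fq'}$ for some modulus $\fq'$, and write
$\beta=y_{\fq'}:\Omega\to B$. For $s\in\Sigma$ define $r_s:\Omega\to[0,1]$ by
\[
r_s(x)|f(x)|^2=\int_{g\in C:\ s(x,g)=s}\min\bigl(|f(x)|^2,|f(xg)|^2\bigr)\,dg,
\]
with $r_s(x)=0$ when $f(x)=0$, and put
\begin{equation}\label{eq:network}
m(b)=\mu_f\{\beta=b\},\qquad c(b,s)=\int_{\beta=b}r_s\,d\mu_f.
\end{equation}
The symmetry required of $c$ follows from \eqref{eq:equivariance} and the
involution of \S\ref{sec:domain}.

\begin{lemma}\label{lem:lift}
Give $B$ the network structure \eqref{eq:network}. Let $\xi:B\to\ell^2(\Gamma)$
satisfy $\xi_b\geq0$ and $\|\xi_b\|\leq1$. Define $\Phi$ on $G(\Ade)$ by
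\[
\Phi(\gamma x)=f(x)\,\xi_{\beta(x)}(\gamma)\qquad(\gamma\in\Gamma,\ x\in\Omega),
\]
and by $\Phi=0$ outside $\Gamma\Omega$. Then $\Phi$ is right $K_\fl$-invariant,
$\|\Phi\|\leq1$, and
\[
\|(T-\lambda)\Phi\|^2\ll\En(\xi)^{1/2}.
\]
\end{lemma}

\begin{proof}
The first two assertions are clear. The operator $H=(T-\lambda)^*(T-\lambda)$ has
the form $H\Phi(x)=\int_Ch(g)\Phi(xg)\,dg$, with $h\ll1$ because $\lambda\ll1$.
Writing $b=\beta(x)$ and $s=s(x,g)$, and summing over $\gamma$, we find
\[
\langle H\Phi,\Phi\rangle=\int_\Omega\int_Ch(g)f(xg)\overline{f(x)}\,
\langle\xi_b,\reg(s)\xi_{s^{-1}b}\rangle\,dg\,dx.
\]
Regard $\theta(x)=\|\xi_{\beta(x)}\|^2$ as a function on $X$. The last inner
product is
\[
\tfrac12\bigl(\theta(x)+\theta(xg)-d(x,g)\bigr),\qquad
d(x,g)=\|\xi_b-\reg(s)\xi_{s^{-1}b}\|^2\leq2.
\]
The first two terms contribute
$\frac12\langle Hf,\theta f\rangle+\frac12\langle\theta f,Hf\rangle=0$. In the
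third, write $|f(x)f(xg)|$ as the product of the larger and the smaller of
$|f(x)|$ and $|f(xg)|$. By Cauchy--Schwarz its contribution is
\[
\ll\Bigl(\iint\max(|f(x)|,|f(xg)|)^2\,d(x,g)\Bigr)^{1/2}\En(\xi)^{1/2}
\leq2\En(\xi)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shifted}]
Let $0<\eps<1$. It suffices to show that every sufficiently large finite set
$\mathcal{P}$ of split primes of degree one contains a prime with
\begin{equation}\label{eq:goal}
\Bigl|\int\phi(xa_\fp)\,d\mu_f(x)\Bigr|\leq9\eps,
\end{equation}
where the required size of $\mathcal{P}$ does not depend on $f$.

\smallskip
\emph{Choice of parameters.}
Take $\eta>0$ so small that, when $\En(\xi)\leq\eta$, the function $\Phi$ of
Lemma \ref{lem:lift} satisfies the hypothesis of Proposition \ref{prop:building}
for our $\eps$. Let $\delta$, $A$ and $p_0$ be given by Proposition
\ref{prop:transfer}. Increase $p_0$ so that the integral \eqref{eq:mix1} is at
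most $\eps$ in absolute value whenever $\norm\fp>p_0$.

Partition $\Omega_S$ into finitely many Borel \emph{cells} $Z$ such that
$|\phi(xz)-\phi(xz')|\leq\eps$ for all $x\in X$ and $z,z'\in Z$. Let $\cR$ be the
family of functions on $\Omega$ made up of the $r_s$ and the indicators of the
sets $Z\times K^S$. Its size does not depend on $f$. Choose $\vartheta>0$ with
\begin{equation}\label{eq:theta}
|\cR|\vartheta\leq\eps,\qquad
8\eps^{-2}|\Sigma|\vartheta+\eps^{-1}(2|\Sigma|\vartheta)^{1/2}\leq\delta,
\end{equation}
and an integer $J\geq|\cR|\vartheta^{-2}$.

Remove from $\mathcal{P}$ the primes that lie in $S$ or have norm at most $p_0$,
and keep just one prime of each norm. If $\mathcal{P}$ was large enough, we can
cut from what remains $J$ nonempty blocks, consecutive in the order of norms,
each containing at least $nA\eps^{-2}$ times as many primes as all the earlier
blocks together. Their products $\fq_1,\dotsc,\fq_J$ are moduli, and
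\begin{equation}\label{eq:growth}
(\norm\fq_j)^{\eps^2}\geq|Y_{\fq_1\dotsm\fq_{j-1}}|^A.
\end{equation}

\smallskip
\emph{Choice of a block.}
Let $\mathsf{E}_j$ denote conditional expectation on $(\Omega,\mu_f)$ given
$y_{\fq_1\dotsm\fq_j}$. Martingale differences are orthogonal, so
$\sum_j\|\mathsf{E}_jr-\mathsf{E}_{j-1}r\|_2^2\leq1$ for each $r\in\cR$. Hence
there is a $j$ with
$\|\mathsf{E}_jr-\mathsf{E}_{j-1}r\|_{L^1(\mu_f)}\leq\vartheta$ for all
$r\in\cR$ simultaneously.

Fix this $j$. Put $\fq=\fq_j$ and $B=Y_{\fq_1\dotsm\fq_{j-1}}$, with the network
structure \eqref{eq:network}. Let $\nu_b$ be the law of $y_\fq$ under $\mu_f$
given $\beta=b$; take it to be uniform if $m(b)=0$. For $r\in\cR$ let $m_r(b,y)$
be the integral of $r\,d\mu_f$ over $\{\beta=b,\ y_\fq=y\}$, and let
$m_r(b)=\sum_ym_r(b,y)$. The choice of $j$ says precisely that
\begin{equation}\label{eq:independence}
\sum_{b,y}|m_r(b,y)-m_r(b)\nu_b(y)|\leq\vartheta\qquad(r\in\cR).
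\end{equation}

We have $m_{r_s}(b)=c(b,s)$. The symmetry of the network $B\times Y_\fq$ gives
$m_{r_s}(b,y)=m_{r_{s^{-1}}}(s^{-1}b,s^{-1}y)$. Applying
\eqref{eq:independence} to $r_s$ and to $r_{s^{-1}}$, we obtain
\[
\sum_bc(b,s)\sum_y|\nu_b(y)-\nu_{s^{-1}b}(s^{-1}y)|\leq2\vartheta.
\]
Since $|\sqrt{t}-\sqrt{t'}|^2\leq|t-t'|$, the unit vectors
$v_b=\sqrt{\nu_b}\in\ell^2(Y_\fq)$ satisfy
\begin{equation}\label{eq:energy-v}
\En(v)\leq2|\Sigma|\vartheta.
\end{equation}

Let $\rho$ be the sum of those $\rho_\fd$ in \eqref{eq:decomp} with
$\norm\fd\geq(\norm\fq)^{\eps^2}$, and let $v_b^\sharp$ be the projection of
$v_b$ to it. Then $\En(v^\sharp)\leq\En(v)$. For $\tau\in[\eps,2\eps]$ put
\[
B_1=\{b:\|v_b^\sharp\|>\tau\},\qquad
u_b=\begin{cases}v_b^\sharp/\|v_b^\sharp\|&(b\in B_1),\\0&(b\notin B_1).\end{cases}
\]
The edges with both ends in $B_1$ contribute at most $4\eps^{-2}\En(v)$ to
$\En(u)$. The contribution of the edges with exactly one end in $B_1$, averaged
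over $\tau$, is at most
\[
\eps^{-1}\sum_{b,s}c(b,s)\,\bigl|\|v_b^\sharp\|-\|v_{s^{-1}b}^\sharp\|\bigr|
\leq\eps^{-1}\En(v)^{1/2}.
\]
By \eqref{eq:theta} and \eqref{eq:energy-v}, we may therefore fix $\tau$ with
$\En(u)\leq\delta$.

\smallskip
\emph{The contribution of $B_1$.}
In view of \eqref{eq:growth}, Proposition \ref{prop:transfer} applies. Let $\xi$
be the map it provides, and let $\Phi$ be as in Lemma \ref{lem:lift}. For
$\fp|\fq$, right translation by $a_\fp$ commutes with $T$. So Proposition
\ref{prop:building} applies to $\Phi(\cdot\,a_\fp^{-1})$ and gives
\begin{equation}\label{eq:part1}
\Bigl|\int_{\beta\in B_1}\phi(xa_\fp)\,d\mu_f(x)\Bigr|
=\Bigl|\int_{G(\Ade)}\phi(xa_\fp)|\Phi(x)|^2\,dx\Bigr|\leq\eps.
\end{equation}

\smallskip
\emph{The contribution of $B\setminus B_1$.}
Let $\fp|\fq$, and let $\Pi_\fp$ be the operator on $\ell^2(Y_\fq)$ that averages
over the coordinate in $Y_\fp$. For $x=(x_S,k)\in\Omega$ we have
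$\phi(xa_\fp)=\phi(x_Sk_\fp a_\fp)$, which depends on $k$ only through
$y_\fp(x)$. If we replace $x_S$ by a chosen point of its cell $Z$, we make an
error of at most $\eps$ and obtain a function $\phi_{Z,\fp}$ on $Y_\fp$. By the
choice of $p_0$, its mean is at most $\eps$ in absolute value. The function
$\Pi_\fp v_b$ does not depend on the coordinate in $Y_\fp$, so
\[
\Bigl|\sum_y\phi_{Z,\fp}(y)\,v_b(y)^2\Bigr|\leq\eps+2\|v_b-\Pi_\fp v_b\|.
\]
Now apply \eqref{eq:independence} to the indicator of each cell, and use
$|\cR|\vartheta\leq\eps$. This gives
\begin{equation}\label{eq:part2}
\Bigl|\int_{\beta\notin B_1}\phi(xa_\fp)\,d\mu_f(x)\Bigr|
\leq3\eps+2\sum_{b\notin B_1}m(b)\|v_b-\Pi_\fp v_b\|.
\end{equation}

Write $v_{b,\fd}$ for the components of $v_b$ in \eqref{eq:decomp}. For
$b\notin B_1$ we have
\[
\sum_{\fp|\fq}\frac{\log\norm\fp}{\log\norm\fq}\|v_b-\Pi_\fp v_b\|^2
=\sum_{\fd|\fq}\frac{\log\norm\fd}{\log\norm\fq}\|v_{b,\fd}\|^2
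\leq\eps^2+\|v_b^\sharp\|^2\leq5\eps^2.
\]
The weights $\log\norm\fp/\log\norm\fq$ sum to one. So for some $\fp|\fq$ the
right side of \eqref{eq:part2} is at most $(3+2\sqrt5)\eps<8\eps$. Together with
\eqref{eq:part1}, this proves \eqref{eq:goal}.
\end{proof}

\section{Approximate eigenfunctions on the building}\label{sec:building}

Here we prove Proposition \ref{prop:building}. Keep the notation of
\S\ref{sec:hecke}. Write $T=U+V$, where $U$ collects the sublattices $L'$ with
$L'\cap e\neq L\cap e$ and $V$ collects those containing $L\cap e$.

\begin{lemma}\label{lem:commutator}
On $\ell^2(\mathcal{V})$ we have $U^*\Phi=\ell^{-(n-1)/2}\,\Phi\circ\sigma$ and
$UU^*=1$. Moreover,
\[
UT^*-T^*U=Q,\qquad\text{where $Q=1-U^*U$ is an orthogonal projection.}
\]
\end{lemma}

\begin{proof}
The lattices $L'$ that occur in $U\Phi(L)$ are exactly those with $\sigma L'=L$,
and there are $\ell^{n-1}$ of them. This gives the formula for $U^*$, and shows
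that $U^*$ is an isometry. Hence $Q$ is a projection.

The lattices $L'$ that occur in $V\Phi(L)$ correspond bijectively to the
sublattices of index $\ell$ in the image of $L$ in $\FF_\fl^n/e$. The map
$\sigma$ does not change images in $\FF_\fl^n/e$. It therefore carries the
lattices occurring in $V\Phi(L)$ bijectively onto those occurring in
$V\Phi(\sigma L)$. Thus $VU^*=U^*V$. Taking adjoints, we see that $U$ commutes
with $V^*$, so that $UT^*-T^*U=UU^*-U^*U=Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:building}]
View $\Phi$ as a square-summable function on $\mathcal{V}$ with values in the
$L^2$ space of the places other than $\fl$. Lemma \ref{lem:commutator} holds for
such functions too. Since $T$ is normal, we may put
\[
\Delta(\Phi)=\|(T-\lambda)\Phi\|=\|(T^*-\bar\lambda)\Phi\|.
\]
If $\|\Phi\|\leq1$, then the lemma gives
\[
\|Q\Phi\|^2=\langle U(T^*-\bar\lambda)\Phi,\Phi\rangle
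-\langle U\Phi,(T-\lambda)\Phi\rangle\leq2\Delta(\Phi).
\]
It also gives $(T^*-\bar\lambda)U=U(T^*-\bar\lambda)-Q$, whence
\[
\Delta(U\Phi)\leq\Delta(\Phi)+\sqrt{2\Delta(\Phi)}.
\]
By induction, for each fixed $j$ we have $\|QU^j\Phi\|\to0$ as
$\Delta(\Phi)\to0$, uniformly in $\Phi$ and $\lambda$.

Fix $R$ so that the integral \eqref{eq:mix2} is at most $\eps/2$ in absolute
value for every $x$. Put $\Phi_R=(U^*)^RU^R\Phi$. The projection $1-(U^*)^RU^R$
equals $\sum_{j<R}(U^*)^jQU^j$, so
\[
\|\Phi-\Phi_R\|^2=\sum_{0\leq j<R}\|QU^j\Phi\|^2\leq(\eps/4)^2
\]
if $\delta$ is small enough. The function $\Phi_R$ is constant on the fibers of
$\sigma^R$. Each fiber has the form $gN_0a_\fl^RL_0$ with $g\in G(\FF_\fl)$. So
for every value of the variables away from $\fl$, the mean of $\phi$ over each
fiber is at most $\eps/2$ in absolute value. Consequently
\[
\Bigl|\int\phi|\Phi|^2\Bigr|\leq\Bigl|\int\phi|\Phi_R|^2\Bigr|+2\|\Phi-\Phi_R\|
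\leq\eps.\qedhere
\]
\end{proof}

\section{From congruence representations to the regular representation}
\label{sec:transfer}

Here we prove Proposition \ref{prop:transfer}. Let $(B,m,c)$ be a network, and
let $B'\subset B$ be a nonempty set on which $m>0$. Write $\En_{B'}$ for the
energy summed only over the edges with both ends in $B'$. For a unitary
representation $\rho$ of $\Gamma$, define an operator $M_\rho$ on
$\ell^2(B',m)\otimes\rho$ by
\[
(M_\rho u)_b=u_b-\frac{1}{2m(b)}\sum_{s:\ s^{-1}b\in B'}
c(b,s)\bigl(u_b-\rho(s)u_{s^{-1}b}\bigr).
\]
It is self-adjoint, and
\begin{equation}\label{eq:dirichlet}
\langle(1-M_\rho)u,u\rangle=\tfrac14\En_{B'}(u),\qquad0\leq M_\rho\leq1.
\end{equation}
Let $(e_b)$ be the orthonormal basis of $\ell^2(B',m)$ formed by the normalized
point masses. In this basis $M_\rho^t$ is the block matrix
$(\rho(\nu^t_{bb'}))_{b,b'}$, where the $\nu^t_{bb'}$ are nonnegative measures on
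$\Sigma^t\subset\Gamma$ that do not depend on $\rho$. Taking $\rho$ trivial shows
that each has mass at most one.

\begin{lemma}\label{lem:gap}
For each $\alpha\in(0,\frac12]$ there are $\delta_1\in(0,1)$, $A$ and $p_0$,
independent of the network and of $B'$, with the following property. If
$\|M_\reg\|\leq1-\alpha$, then $\|M_{\rho_\fq}\|\leq1-\delta_1$ for every
$p_0$-rough modulus $\fq\neq(1)$ with $\norm\fq\geq|B'|^A$.
\end{lemma}

\begin{proof}
Let $c_0$ be the constant of Lemma \ref{lem:girth}. Put $q=\norm\fq$ and
$t=\lfloor c_0\log q\rfloor$. We take $p_0$ large enough that $t\geq1$ and that
the lemmas of the appendices apply.

Let $\Lambda$ be a subgroup of $\Gamma$, and let $\fq'$ be a divisor of $\fq$
such that, for each $\fp|\fq'$, the reduction of $\Lambda$ modulo $\fp$ does not
contain $\PSL_n(\fo/\fp)$. We claim that
\begin{equation}\label{eq:nonconc}
\nu^t_{bb'}(\gamma\Lambda)\leq2(\norm\fq')^{-\alpha c_0}\qquad(\gamma\in\Gamma).
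\end{equation}
Put $r=\lfloor c_0\log\norm\fq'\rfloor\leq t$, and let $M$ be the operator
attached to $\ell^2(\Gamma/\Lambda)$. Since $M$ is a self-adjoint contraction,
\[
\nu^t_{bb'}(\gamma\Lambda)
=\langle M^t(e_{b'}\otimes\delta_\Lambda),e_b\otimes\delta_{\gamma\Lambda}\rangle
\leq\|M^r(e_{b'}\otimes\delta_\Lambda)\|=\nu^{2r}_{b'b'}(\Lambda)^{1/2}.
\]
By Lemma \ref{lem:girth}, the group $\Lambda_0$ generated by
$\Lambda\cap\Sigma^{2r}$ is amenable. So $\ell^2(\Gamma/\Lambda_0)$ is weakly
contained in the regular representation, and
\[
\nu^{2r}_{b'b'}(\Lambda)=\nu^{2r}_{b'b'}(\Lambda_0)
\leq\|M_{\ell^2(\Gamma/\Lambda_0)}\|^{2r}\leq(1-\alpha)^{2r}.
\]
This proves \eqref{eq:nonconc}.

Let $\cG=\SL_n(\mathbb{Z}/q\mathbb{Z})$, and let $\Gamma_0\leq\Gamma$ be the
preimage of $\overline{\cG}=\prod_{p|q}\PSL_n(\Fp)$. Its index is at most $n^k$,
where $k$ is the number of primes dividing $q$. Restrict $\nu^t_{bb'}$ to one
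left coset of $\Gamma_0$, translate it to $\Gamma_0$, push it forward to
$\overline{\cG}$, and spread it evenly over the fibers of
$\cG\to\overline{\cG}$. Call the resulting measure $\nu$. After the restriction,
none of these operations changes the norm of the operator obtained by applying
$\rho_\fq$.

Let $H\leq\cG$. Let $\Lambda\leq\Gamma_0$ be the preimage of the image of $H$ in
$\overline{\cG}$, and let $\fq'$ be the product of the primes $\fp|\fq$ at which
$H$ does not map onto $\SL_n(\fo/\fp)$. As $\SL_n(\fo/\fp)$ is perfect, $H$ does
not map onto $\PSL_n(\fo/\fp)$ at these primes either. By \eqref{eq:nonconc} and
Lemma \ref{lem:finite}(2),
\[
\nu(gH)\leq2[\cG:H]^{-\kappa}\quad(g\in\cG),\qquad\kappa=\alpha c_0/n^2.
\]
Lemma \ref{lem:flatten} now gives $\|\rho_\fq(\nu)\|\leq q^{-c_1}$, where $c_1>0$
depends only on $n$ and $\kappa$. Summing over the cosets of $\Gamma_0$, and
bounding the norm of a block matrix by its size times its largest block, we get
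\[
\|M_{\rho_\fq}\|^t\leq|B'|\,n^kq^{-c_1}\leq q^{-c_1/2},
\]
provided that $A\geq4/c_1$ and $p_0\geq n^{4/c_1}$. Hence
$\|M_{\rho_\fq}\|\leq\exp(-c_1/(2c_0))$.
\end{proof}

For maps $w:B'\to\ell^1(\Gamma)$, define $\En^1_{B'}(w)$ as we defined
$\En_{B'}(w)$, but with the $\ell^1$ norm in place of the squared $\ell^2$ norm.

\begin{lemma}\label{lem:folner}
Suppose that $\|M_\reg\|>1-\alpha$. Then there are a nonempty set $B''\subset B'$
and a map $w:B'\to\ell^1(\Gamma)$ such that
\[
w_b\geq0,\qquad\|w_b\|_1=1_{B''}(b),\qquad
\En^1_{B'}(w)\leq12\sqrt\alpha\,m(B'').
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dirichlet} there is a $\zeta\neq0$ with
$\En_{B'}(\zeta)\leq4\alpha\|\zeta\|^2$. Put $z_b=|\zeta_b|^2$ and
$h_b=\|z_b\|_1$. By Cauchy--Schwarz,
\[
\En^1_{B'}(z)\leq2\|\zeta\|\,\En_{B'}(\zeta)^{1/2}
\leq4\sqrt\alpha\sum_bm(b)h_b.
\]
For $\tau>0$ let $w^\tau_b=z_b/h_b$ if $h_b>\tau$, and let $w^\tau_b=0$
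otherwise. For an edge $(b,s)$, with $b'=s^{-1}b$, we have
\begin{align*}
\int_0^\infty\|w^\tau_b-\reg(s)w^\tau_{b'}\|_1\,d\tau
&=|h_b-h_{b'}|+\min(h_b,h_{b'})
\Bigl\|\frac{z_b}{h_b}-\frac{\reg(s)z_{b'}}{h_{b'}}\Bigr\|_1\\
&\leq2|h_b-h_{b'}|+\|z_b-\reg(s)z_{b'}\|_1\\
&\leq3\|z_b-\reg(s)z_{b'}\|_1,
\end{align*}
where the term with the minimum is read as zero if $h_bh_{b'}=0$. On the other
hand, $\int_0^\infty m\{h>\tau\}\,d\tau=\sum_bm(b)h_b$. So $w=w^\tau$ and
$B''=\{h>\tau\}$ have the required properties for some $\tau<\max_bh_b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Choose $\alpha\in(0,\frac12]$ with $48\sqrt\alpha\leq\eta$. Take $\delta_1$, $A$
and $p_0$ from Lemma \ref{lem:gap}, and put $\delta=\eta\delta_1/4$. Points with
$m(b)=0$ affect no energy, so we may assume that $m>0$ on $B_1$.

Call an edge $(b,s)$ \emph{good} if both its ends lie in $B_1$ and
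$\|u_b-\rho(s)u_{s^{-1}b}\|^2\leq\delta_1$. The other edges that meet $B_1$ have
total conductance at most $\delta/\delta_1=\eta/4$. They therefore contribute at
most $\eta/2$ to the energy of any $\xi$ with $\xi_b\geq0$ and
$\|\xi_b\|=1_{B_1}(b)$. Set the conductance of every edge that is not good equal
to zero. The result is again a network, and it suffices to find a $\xi$ of energy
at most $\eta/2$ in it.

Let $B'\subset B_1$ be nonempty. Testing \eqref{eq:dirichlet} on $u|_{B'}$ gives
$\|M_\rho\|\geq1-\delta_1/4$. Hence $\|M_{\rho_\fd}\|>1-\delta_1$ for some
summand $\rho_\fd$ of $\rho$. By Lemma \ref{lem:gap}, we have
$\|M_\reg\|>1-\alpha$. Thus Lemma \ref{lem:folner} applies to every nonempty
$B'\subset B_1$.

Start with $B'=B_1$. Apply Lemma \ref{lem:folner}, define $\xi_b=\sqrt{w_b}$ for
$b\in B''$, replace $B'$ by $B'\setminus B''$, and repeat until nothing is left.
Consider a good edge $(b,s)$ at the first stage at which one of its ends lies in
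$B''$. If both ends do, then its contribution to $\En(\xi)$ is at most its
contribution to $\En^1_{B'}(w)$. If only one does, then it contributes $c(b,s)$
to $\En^1_{B'}(w)$ and at most $2c(b,s)$ to $\En(\xi)$. Summing over the stages,
we conclude that
\[
\En(\xi)\leq24\sqrt\alpha\,m(B_1)\leq\eta/2.\qedhere
\]
\end{proof}

\appendix

\section{Subgroups}

\begin{lemma}\label{lem:subgroups}
A subgroup of $G(\FF)$ that is not Zariski dense in $G$ has an abelian subgroup
of finite index.
\end{lemma}

\begin{proof}
Work over $\EE$, and let $H$ be the identity component of the Zariski closure. We
may assume that $H\neq1$. The group $G(\EE)=D^*/\EE^*$ has no nontrivial
unipotent element, so $H$ is reductive. A maximal $\EE$-torus of $H$ is then
nontrivial. It lies in a maximal $\EE$-torus $\mathbf{T}$ of $G$, which comes
from a subfield of $D$ of degree $n$.

The Galois group permutes the $n$ embeddings of this subfield transitively. Since
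$n$ is prime, its image contains an $n$-cycle, which acts irreducibly on
$X_*(\mathbf{T})\otimes\mathbb{Q}=\mathbb{Q}^n/\mathbb{Q}$. So $\mathbf{T}$ has
no nontrivial proper subtorus over $\EE$, and $\mathbf{T}\subset H$. The roots of
$H$ form a closed symmetric subset of $A_{n-1}$, and thus define a Galois-stable
partition of the $n$ embeddings. Its parts have equal size, so that size is $1$
or $n$. As $H\neq G$, we conclude that $H=\mathbf{T}$.
\end{proof}

\begin{lemma}\label{lem:finite}
There are integers $j_0\geq1$ and $p_1$, depending only on $n$, with the
following properties.
\begin{enumerate}
\item Let $p>p_1$, and let $H\leq\PGL_n(\Fp)$ be a subgroup that does not contain
$\PSL_n(\Fp)$. Then either $H$ acts reducibly on $\mathfrak{sl}_n(\Fp)$, or
$[x^{j_0},y^{j_0}]=1$ for all $x,y\in H$.
\item Let $q$ be squarefree with all its prime factors greater than $p_1$, and
let $H\leq\SL_n(\mathbb{Z}/q\mathbb{Z})$. Let $q'$ be the product of the primes
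$p|q$ for which $H$ does not map onto $\SL_n(\Fp)$. Then $H$ has index at most
$(q')^{n^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $p\nmid|H|$, then by Jordan's theorem $H$ has an abelian normal subgroup
of bounded index, and the second alternative holds. Otherwise, the logarithms of
the elements of order $p$ in the preimage of $H$ in $\GL_n(\Fp)$ span a nonzero
$H$-stable subspace of $\mathfrak{sl}_n(\Fp)$. Nori \cite[Theorem B]{Nori} shows
that, for large $p$, these elements generate the same group as all the elements
of order $p$ in $\mathbf{H}(\Fp)$, where $\mathbf{H}$ is the algebraic group
generated by the one-parameter subgroups through them. If $H$ acted irreducibly,
we would have $\mathbf{H}=\SL_n$ and hence $H\supset\PSL_n(\Fp)$.

(2) By Larsen and Pink \cite[Theorem 0.2]{LP}, a nonabelian composition factor of
a subgroup of $\GL_n(\mathbf{F}_{p'})$ either has bounded order or is of Lie type
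in characteristic $p'$. So for large $p\neq p'$ it is not $\PSL_n(\Fp)$. Now let
$p$ divide $q/q'$. Then $\PSL_n(\Fp)$ is a composition factor of $H$, but not of
the image of $H$ modulo $q/p$. It is therefore a composition factor of the
kernel, which is a normal subgroup of $\SL_n(\Fp)$. Hence $H$ contains the whole
factor $\SL_n(\Fp)$, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:girth}
There is a $c_0>0$ with the following property. Let $\Lambda\leq\Gamma$, and let
$\fq$ be a $p_1$-rough modulus such that, for each $\fp|\fq$, the reduction of
$\Lambda$ modulo $\fp$ does not contain $\PSL_n(\fo/\fp)$. Then for each integer
$r$ with $0\leq r\leq c_0\log\norm\fq$, the set $\Theta=\Lambda\cap\Sigma^{2r}$
generates an amenable group.
\end{lemma}

\begin{proof}
We may assume that $r\geq1$. Let $d=n^2-1$ and $k=d^2+2$. Use an $\fo_S$-basis of
the Lie algebra to view $\Ad g$ as a vector with $d^2$ entries, and define a
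regular function on $G^k$ by
\[
P(g_1,\dotsc,g_{d^2},x,y)=\det(\Ad g_1,\dotsc,\Ad g_{d^2})\cdot
\bigl(\tr\Ad[x^{j_0},y^{j_0}]-d\bigr).
\]
The first factor is not identically zero, by Burnside's theorem. Neither is the
second, since the power map is dominant and not every commutator in $G$ has
adjoint trace $d$. So $P\neq0$. By Lemma \ref{lem:finite}(1), the values of $P$
on $\Lambda^k$ lie in $\fq\fo_S$.

The right translates of $P$ span a space $\mathcal{W}$ of some finite dimension
$w$. On $(\Theta^w)^k$ we have $\prod_{v\in S}|P|_v\leq C_1^r$ for a constant
$C_1>1$. Take $c_0<1/\log C_1$. The product formula then forces $P$ to vanish on
$(\Theta^w)^k$.

We finish with the escape argument of \cite{EMO}, in a linear form. Let
$\mathcal{W}_i\subset\mathcal{W}$ be the subspace of functions that vanish on
$(\Theta^i)^k$. These subspaces decrease, and $\mathcal{W}_{i+1}$ consists of the
functions whose right translates by $\Theta^k$ all lie in $\mathcal{W}_i$. So the
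sequence is constant from $i=w$ on. Thus $P$ vanishes on
$\langle\Theta\rangle^k$, and $\langle\Theta\rangle$ is not Zariski dense. By
Lemma \ref{lem:subgroups} it is amenable.
\end{proof}

\section{Flattening}

Let $q>1$ be squarefree, with all its prime factors large in terms of $n$, and
let $\cG=\SL_n(\mathbb{Z}/q\mathbb{Z})$. We use the following two results.
\begin{enumerate}
\item[(a)] \emph{Balog--Szemer\'edi--Gowers} \cite[Lemma 15]{Varju}. Let $\nu$ be
a symmetric probability measure on $\cG$, let $K>2$, and suppose that
$\|\nu*\nu\|_2>\|\nu\|_2/K$. Then there is a symmetric set $\mathcal{A}$ with
\[
|\mathcal{A}|\leq K^{O(1)}\|\nu\|_2^{-2},\qquad
|\mathcal{A}^3|\leq K^{O(1)}|\mathcal{A}|,\qquad
\min_{\mathcal{A}}\nu*\nu\geq K^{-O(1)}|\mathcal{A}|^{-1}.
\]
\item[(b)] \emph{The product theorem} \cite[Proposition 14]{Varju}, which for
general $n$ relies on \cite{BGT,PS}; see also \cite{SGV}. For each $\eps_1>0$
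there is a $\delta_2=\delta_2(n,\eps_1)>0$ such that the following holds. If a
symmetric set $\mathcal{A}\subset\cG$ satisfies $|\mathcal{A}|<|\cG|^{1-\eps_1}$
and
\[
|\mathcal{A}\cap gH|<[\cG:H]^{-\eps_1}|\cG|^{\delta_2}|\mathcal{A}|
\]
for all $g\in\cG$ and all proper subgroups $H$, then
$|\mathcal{A}^3|\gg_{n,\eps_1}|\mathcal{A}|^{1+\delta_2}$.
\end{enumerate}
The next lemma follows from them by the argument of Bourgain and Gamburd
\cite{BG}. We include the deduction because our measures are not convolution
powers of a fixed measure.

\begin{lemma}\label{lem:flatten}
For each $\kappa>0$ there are $c_1>0$ and $p_2$, depending only on $n$ and
$\kappa$, with the following property. Suppose that every prime factor of $q$
exceeds $p_2$. Let $\nu$ be a nonnegative measure on $\cG$, of mass at most one,
with $\nu(gH)\leq2[\cG:H]^{-\kappa}$ for all $g\in\cG$ and $H\leq\cG$. Then
$\|\rho(\nu)\|\leq q^{-c_1}$ for every irreducible unitary representation $\rho$
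of $\cG$ of dimension at least $q$.
\end{lemma}

\begin{proof}
Put $\eps_1=\min(\kappa,1/(4n^2))$. Let $\beta>0$ be small in terms of $n$ and
$\kappa$, and let $p_2$ be large in terms of $\beta$. We may assume that $\nu$
has mass at least $|\cG|^{-\beta}$, since otherwise the bound is trivial. Let
$\nu_0$ be the probability measure proportional to $\nu$, and put
$\nu_{j+1}=\check\nu_j*\nu_j$, where $\check\nu_j(g)=\nu_j(g^{-1})$. Then $\nu_j$
is symmetric for $j\geq1$, and
\[
\|\rho(\nu_j)\|=\|\rho(\nu_0)\|^{2^j},\qquad
\nu_j(gH)\leq2|\cG|^\beta[\cG:H]^{-\kappa}.
\]

We claim that if $j\geq1$ and $\|\nu_j\|_2\geq|\cG|^{-1/2+\eps_1}$, then
$\|\nu_{j+1}\|_2\leq|\cG|^{-\beta}\|\nu_j\|_2$. If not, then (a) gives a
symmetric set $\mathcal{A}$ with
\[
|\mathcal{A}|\leq|\cG|^{1-2\eps_1+O(\beta)},\qquad
|\mathcal{A}^3|\leq|\cG|^{O(\beta)}|\mathcal{A}|,\qquad
\frac{|\mathcal{A}\cap gH|}{|\mathcal{A}|}\leq|\cG|^{O(\beta)}[\cG:H]^{-\kappa}.
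\]
Taking $H=1$ shows that $|\mathcal{A}|\geq|\cG|^{\kappa/2}$. By (b), we then have
$|\mathcal{A}^3|\gg|\cG|^{\kappa\delta_2/2}|\mathcal{A}|$. This is a
contradiction when $\beta$ is small and $p_2$ is large, so the claim holds.

It follows that $\|\nu_j\|_2<|\cG|^{-1/2+\eps_1}$ for some $j\leq2+1/\beta$. By
Plancherel's formula and the bound $|\cG|\leq q^{n^2}$,
\[
q\,\|\rho(\nu_j)\|^2\leq|\cG|\,\|\nu_j\|_2^2\leq|\cG|^{2\eps_1}\leq q^{1/2}.
\]
Hence $\|\rho(\nu)\|\leq\|\rho(\nu_0)\|\leq q^{-2^{-j-2}}$.
\end{proof}

\end{document}
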